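\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\tr}{tr}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{On the Sample Complexity of Classical Shadows\\ with Many Observables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A classical shadow is a measurement record of an unknown quantum state, from which one can later estimate observables that were not known at the time of measurement. The number of copies needed for one observable was recently determined. For $m$ observables the best known protocols multiply that number by $\log m$, and it has been open whether this factor is necessary when copies may be measured jointly.

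We show that it is not, and we find the correct dependence. For states of rank at most $r$ and observables with $\|O\|\le1$ and $\tr O^2\le B$, the optimal number of copies for accuracy $\eps$ and failure probability $\delta$ is
\[
\Theta\Big(s+\min\big\{\sqrt{rBs},\,(Bs)^{2/3}\big\}\Big),\qquad s=\frac{\log(m/\delta)}{\eps^2},
\]
until $m$ is so large that tomography is as cheap. This improves both the known upper bound and the known lower bound. For general mixed states and adaptive measurements of at most $t$ copies at a time, the answer is $\Theta(s+(Bs)^{2/3}+Bs/\sqrt t)$. The lower bounds build on Han's method for adaptive property estimation, in which each hypothesis is given its own loss function. The upper bounds come from a linear estimator with sub-Gaussian tails.
\end{abstract}

\tableofcontents

\section{Introduction and Main Results}
Let $\rho$ be an unknown quantum state on $\bC^d$. Many quantities of experimental interest, such as fidelities, energies and entanglement witnesses, are expectation values
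\[
\tr(O_1\rho),\ \ldots,\ \tr(O_m\rho)
\]
of Hermitian matrices with $\|O_i\|\le1$. A basic statistical question is how many copies of $\rho$ are needed to estimate all of them within $\eps$, with probability at least $1-\delta$.

This question has been studied in two models. In \emph{shadow tomography} \cite{Aar18} the observables are given in advance and the measurement may be designed for them. There, $O(\log(m)\log(m/\delta)/\eps^2)$ copies suffice in any dimension \cite{GPSTW26}.

In the model of \emph{classical shadows} \cite{HKP20} the copies are measured first, and one classical record must serve whichever list of observables is supplied afterwards. The cost now depends on a bound $B$ on $\tr O_i^2$. Huang, Kueng and Preskill showed that it is $\Theta(B\log(m)/\eps^2)$ for a fixed sequence of single-copy measurements. Joint measurements of several copies do better \cite{GPS24,GLM24,CLL24b}. For states of rank at most $r$ and constant $\delta$, the best known bound, due to Pelecanos, Spilecki and Wright \cite{PSW25} (see also \cite{PSTW25}), is
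\begin{equation}\label{eq:psw}
O\left(\log m\cdot\left(\frac1{\eps^2}+\min\left\{\frac{\sqrt{rB}}{\eps},\frac{B^{2/3}}{\eps^{4/3}}\right\}\right)\right).
\end{equation}
Svetlichnyy \cite{Sve26} recently proved a matching rank-dependent lower bound for a single observable.

Classical shadows were introduced in order to predict \emph{many} observables, and here the picture is incomplete. The factor $\log m$ in \eqref{eq:psw} comes from repeating a one-observable protocol and taking medians. To our knowledge, lower bounds for joint measurements attach this factor only to the term $1/\eps^2$. This leads to the following question.
\begin{center}
\emph{How many copies does a classical shadow need in order to predict $m$ observables,\\ when arbitrary measurements are allowed?}
\end{center}

Two answers suggest themselves. Repetition could be optimal, as it is for single-copy measurements. Or the two known lower bounds could simply add, so that the cost of not knowing the observables is paid only once. We show that both answers are wrong. Our contributions are as follows.
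\begin{enumerate}
\item We determine the sample complexity of classical shadows up to an absolute constant. The two terms in the minimum in \eqref{eq:psw} should carry the factors $(\log m)^{1/2}$ and $(\log m)^{2/3}$, respectively.
\item For general mixed states, we determine the sample complexity when at most $t$ copies are measured at a time, for every $t$ and with adaptivity allowed. The case $t=1$ extends the lower bound of \cite{HKP20} to all adaptive single-copy protocols.
\item We treat classical shadows as a problem of adapting to a family of loss functions, in the sense of Han \cite{Han21}. We give a version of Han's Fano argument that needs no assumption on the estimator and allows composite hypotheses.
\end{enumerate}

Section \ref{sec:notation} fixes notation, Section \ref{sec:results} states the results, and Section \ref{sec:related} reviews earlier work. Theorems \ref{thm:main} and \ref{thm:t} are proved in Sections \ref{sec:main} and \ref{sec:t}. Section \ref{sec:conclusion} lists some open problems.

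\subsection{Notations}\label{sec:notation}
Logarithms are natural. We write $\|\cdot\|$ and $\|\cdot\|_\F$ for the operator and Frobenius norms, and $\preceq$ for the semidefinite order. Let $\calD_{d,r}$ be the set of density matrices on $\bC^d$ of rank at most $r$. Let $\calO_{d,B}$ be the set of Hermitian $d\times d$ matrices with $\|O\|\le1$ and $\tr O^2\le B$. For a matrix $H$, the operator $H^{(u)}=\sum_{i=1}^uI^{\otimes(i-1)}\otimes H\otimes I^{\otimes(u-i)}$ acts on $u$ copies.

A measurement is a positive operator-valued measure (POVM). We write it through a density $M_y\succeq0$ with $\int M_y\,dy=I$, where $dy$ is the trace of the POVM. Mutual information is denoted by $I(\cdot\,;\cdot)$. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide absolute constants only.

\subsection{Main Results}\label{sec:results}
A \emph{protocol with $n$ copies} consists of a measurement of $\rho^{\otimes n}$, with outcome $Y$, and a possibly randomized decoder. The decoder maps $(Y,O_1,\ldots,O_m)$ to estimates $\widehat o_1,\ldots,\widehat o_m$. The measurement does not depend on the observables. We require
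\begin{equation}\label{eq:goal}
\bP_\rho\Big(\max_{i\le m}|\widehat o_i-\tr(O_i\rho)|>\eps\Big)\le\delta
\qquad\text{for all }\rho\in\calD_{d,r}\text{ and }O_1,\ldots,O_m\in\calO_{d,B}.
\end{equation}
Let $n^\star$ be the least $n$ for which such a protocol exists. Throughout the paper,
\[
d\ge2,\qquad 1\le r\le d,\qquad 1\le B\le d,\qquad 0<\eps\le\tfrac1{64},\qquad 0<\delta\le\tfrac13,
\]
and we abbreviate
\[
L=\log(m/\delta),\qquad s=L/\eps^2,\qquad k=\min\{r,B\}.
\]

\begin{theorem}\label{thm:main}
If $1\le m\le e^{dk}$, then
\begin{equation}\label{eq:main}
n^\star\asymp s+\min\big\{\sqrt{rBs},\,(Bs)^{2/3}\big\}.
\end{equation}
The upper bound holds for every $m$. It is attained by a decoder of the form $\widehat o_i=\tr(O_i\widehat\rho)$, where $\widehat\rho$ is a Hermitian matrix computed from $Y$.
\end{theorem}

At $m=e^{dk}$ the cost reaches that of tomography and stops growing. For constant confidence we therefore have the answer for every $m$.

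\begin{corollary}\label{cor:all}
For $\delta=1/3$ and every $m\ge1$, \eqref{eq:main} holds with $s$ replaced by $\min\{\log(3m),dk\}/\eps^2$.
\end{corollary}

We make two comparisons. First, take $r=B=d$ and constant $\eps,\delta$. Theorem \ref{thm:main} gives $n^\star\asymp(d\log m)^{2/3}$ for $2\le m\le e^{d^2}$. At $m\approx e^d$, the previous bounds were $n^\star\gtrsim d$ from \cite{Aar18} and $n^\star\lesssim d^{5/3}$ from \eqref{eq:psw}. The true order is $d^{4/3}$. For pure states, the term $\sqrt B\log(m/\delta)/\eps$ of \cite{GPS24} improves to $\sqrt{B\log(m/\delta)}/\eps$. We claim no novelty when $m$ and $\delta$ are both constant.

Second, $s$ is the familiar cost of estimating $m$ bounded means from classical samples. Theorem \ref{thm:main} says that
\[
\frac{n^\star}{s}\asymp1+\min\Big\{\Big(\frac{rB}{s}\Big)^{1/2},\Big(\frac{B^2}{s}\Big)^{1/3}\Big\}.
\]
So a classical shadow attains the classical rate if and only if $\eps\lesssim\sqrt{L/(Bk)}$. For $r=B=d$ this was known in the range $\eps\lesssim d^{-12}$ \cite{CLL24b}, and then for $\eps\lesssim1/d$ \cite{PSW25}. The exact range is $\eps\lesssim\sqrt L/d$.

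Our second result concerns limited entanglement. A \emph{$t$-copy protocol} works in rounds. In each round it chooses a number $u\le t$ and a measurement of $u$ fresh copies, using earlier outcomes and its own randomness. It keeps only classical information between rounds, and it uses at most $n$ copies in total. Let $n_t^\star$ be the least $n$ for which a $t$-copy protocol satisfies \eqref{eq:goal}.

\begin{theorem}\label{thm:t}
If $r=d$ and $m/\delta\le e^{dB}$, then for every $t\ge1$,
\[
n_t^\star\asymp s+(Bs)^{2/3}+\frac{Bs}{\sqrt t}.
\]
The upper bound is attained without adaptivity.
\end{theorem}

Thus the unrestricted rate is reached exactly when $t\gtrsim\min\{B^2,(Bs)^{2/3}\}$. When $s\le B^2$, this means that a constant fraction of all the copies must be measured together. At $B=d$ and $L=d^2$ the formula becomes $d^2/\eps^2+d^3/(\eps^2\sqrt t)$, which is the known cost of $t$-copy tomography \cite{PSW25,KLMR26,NZ26}.

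\subsection{Related Work}\label{sec:related}
\noindent\textbf{Classical Shadows.} Grier, Pashayan and Schaeffer \cite{GPS24} debiased Hayashi's measurement \cite{Hay98} to handle pure states. They also gave a single-observable lower bound that is tight up to logarithms when $B\le\eps d$. For mixed states, \cite{PSW25} debiased Keyl's algorithm, and \cite{PSTW25} obtained the same second moments by running Hayashi's measurement on a ``quasi-purification''. These papers bound the variance and then take medians. Our measurement is a Gaussian version of the one in \cite{PSTW25}, and it is also related to the pretty good measurements of \cite{HHJ16}. What we add is a bound on its Laplace transform, and a truncation of Young diagrams that keeps the tails sub-Gaussian at every confidence level.

The lower bounds of \cite{GPS24,Sve26} use, or are modeled on, one-way communication lower bounds for Boolean hidden matching. Lowe and Nayak \cite{LN25} proved single-copy lower bounds that allow adaptivity when the number of measurement settings is limited.

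\step{Information Bounds in Tomography.} Chen, Li and Liu \cite{CLL24a} discovered the $\sqrt t$ tradeoff for $t$-copy tomography. Their lower bound was extended to all $t$ by Keskin, Luo, Majid and Radzihovsky \cite{KLMR26}, and to low rank by Nayak and Zhou \cite{NZ26}. Both papers bound Fisher information. We follow \cite{KLMR26} in passing from Fisher information to mutual information by a log-Sobolev inequality, a device from \cite{ALPC19}. Our Lemma \ref{lem:fisher} also applies to mixtures of tensor powers, which is what the dependence on $r$ requires. To build such mixtures we reweight a random matrix by a power of its trace. Fanizza, O'Donnell and Wadhwa \cite{FOW26} used this kind of reweighting for spectrum estimation.

\step{Adaptation to a Family of Losses.} Han \cite{Han21} showed that one plug-in estimator of a discrete distribution cannot be optimal for all Lipschitz symmetric properties at high accuracy. The proof gives each hypothesis its own property, and applies Fano's inequality under a separation condition that holds only with some probability. This is the starting point of our lower bounds. A close relative in the quantum literature is the single-copy lower bound of \cite{HKP20}, which encodes a message in a randomly rotated family of states and decodes it with matching observables.

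\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Section \ref{sec:idea} explains the approach to the lower bound, and Sections \ref{sec:fano} and \ref{sec:info} develop the tools. The lower bound is proved in Section \ref{sec:lower}. The upper bound and Corollary \ref{cor:all} are proved in Section \ref{sec:upper}.

\subsection{High-level Idea}\label{sec:idea}
Any fixed observable can be estimated by measuring it directly. A strong lower bound must therefore use the fact that one record serves all observables. Following \cite{Han21}, we give each hypothesis its own loss. Hypotheses are indexed by a unitary $U$. The loss attached to $U$ is the error on an observable $O_U$ whose expectation is unusually large under $U$.

Two changes to Han's argument are needed. First, a shadow need not be a plug-in estimator, so it could report a large value for every $O_U$ at once. We exclude this by adding observables $O_{U'}$ with independent $U'$ to the list. These usually have small expectations, and the shadow must estimate them too. So with good probability it singles out the true hypothesis.

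Second, our main hypotheses are composite. Given $U$, we draw a random low-rank state that leans slightly towards the range of $O_U$. Most of the randomness in this state is unrelated to $U$. We show that a measurement of $n$ copies then reveals only about $\eps^2(n^2/k+n^{3/2})/B$ nats about $U$. Fano's inequality demands about $L$ nats, and the comparison gives the minimum in \eqref{eq:main}.

\subsection{Fano's Inequality with Tailored Observables}\label{sec:fano}
We will use the elementary inequality
\begin{equation}\label{eq:delta}
4\delta(1-\delta)\le\delta^{1/10}\qquad(0<\delta\le1/3).
\end{equation}
It holds at $\delta=1/3$, and $\delta^{9/10}(1-\delta)$ is increasing on this range.

\begin{lemma}\label{lem:fano}
Suppose that a protocol with $n$ copies satisfies \eqref{eq:goal}. Let $Y$ be the outcome of $121$ independent runs of its measurement, which use $N=121n$ copies. Let $(U,\rho)$ be a random pair with $\rho\in\calD_{d,r}$, and let $O_U\in\calO_{d,B}$ be determined by $U$. Let $U'$ have the law of $U$ and be independent of $(U,\rho)$. If for some $\tau\in\mathbb R$ and $K\ge6$,
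\begin{equation}\label{eq:sep}
\bP\big(\tr(O_U\rho)\le\tau+\eps\big)\le\frac1{10}
\qquad\text{and}\qquad
\bP\big(\tr(O_{U'}\rho)\ge\tau-\eps\big)\le e^{-K},
\end{equation}
then $I(U;Y)\ge\frac14\min\{L,K\}$.
\end{lemma}

\begin{proof}
For a list of $m$ observables, take coordinatewise medians over the runs. By the Chernoff bound and \eqref{eq:delta}, this fails with probability at most $(4\delta(1-\delta))^{121/2}\le\delta^6$. A list of at most $20m/\delta$ observables splits into at most $21/\delta$ lists of length $m$, after padding with zeros. Hence $Y$ yields $\eps$-accurate estimates for the whole list, except with probability $21\delta^5<1/10$.

Let $M=\lfloor\min\{20m/\delta,\,e^K/10\}\rfloor$. Then $M\ge40$ and $\log M\ge\min\{L,K/2\}$. Draw independent copies $U_1,\ldots,U_M$ of $U$, and an independent uniform index $Z\in\{1,\ldots,M\}$. Draw $\rho$ from its conditional law given $U=U_Z$, measure it to obtain $Y$, and estimate $O_{U_1},\ldots,O_{U_M}$.

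By \eqref{eq:sep} and a union bound, with probability at least $7/10$ the index $Z$ is the only one whose estimate exceeds $\tau$. Fano's inequality gives
\[
I(Z;Y,U_1,\ldots,U_M)\ge\tfrac7{10}\log M-\log2\ge\tfrac12\log M.
\]
Since $Z$ is independent of $U_1,\ldots,U_M$, the left side equals $I(Z;Y\mid U_1,\ldots,U_M)$, which is at most $I(Z,U_1,\ldots,U_M;Y)$. The last quantity equals $I(U_Z;Y)$, because $Y$ depends on these variables only through $U_Z$. Finally, $(U_Z,Y)$ has the law of $(U,Y)$.
\end{proof}

\subsection{The Information in a Joint Measurement}\label{sec:info}

\noindent\textbf{The unitary group.} For a function $f$ on $\mathrm U(D)$ and an anti-Hermitian matrix $X$, put $\partial_Xf(U)=\frac{d}{dx}f(e^{xX}U)|_{x=0}$. Let $\|\nabla f\|$ be the maximum of $|\partial_Xf|$ over $\|X\|_\F=1$.

Let $U$ be Haar distributed, and let $f$ be $\ell$-Lipschitz in the Frobenius norm. Meckes and Meckes \cite[Theorem 15 and Corollary 17]{MM13} proved that
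\begin{equation}\label{eq:lsi}
\mathrm{Ent}(f^2)\le\frac{12}{D}\,\bE\|\nabla f\|^2,
\qquad
\bP(f-\bE f\ge x)\le\exp\Big(-\frac{Dx^2}{12\ell^2}\Big),
\end{equation}
where $\mathrm{Ent}(g)=\bE[g\log g]-\bE g\log\bE g$. If $P$ is a projection and $C$ is Hermitian, then $U\mapsto\tr(UPU^*C)$ is $2\|C\|_\F$-Lipschitz. Thus, for either sign,
\begin{equation}\label{eq:conc}
\bP\Big(\pm\Big[\tr(UPU^*C)-\frac{\tr P\,\tr C}{D}\Big]\ge x\Big)\le\exp\Big(-\frac{Dx^2}{48\|C\|_\F^2}\Big).
\end{equation}

If $Y$ has density $p_U(y)$ given $U$, let
\[
\calJ(U)=\int\frac{\|\nabla p_U(y)\|^2}{p_U(y)}\,dy
\]
be the trace of its Fisher information. Since $I(U;Y)=\int\mathrm{Ent}(p_U(y))\,dy$, applying \eqref{eq:lsi} to $\sqrt{p_U(y)}$ gives, as in \cite{ALPC19},
\begin{equation}\label{eq:mi}
I(U;Y)\le\frac3D\,\bE\,\calJ(U).
\end{equation}

\step{Schur--Weyl duality.} The space $(\bC^D)^{\otimes u}$ splits into isotypic components, indexed by the partitions $\lambda$ of $u$ with at most $D$ rows. Let $\Pi_\lambda$ be the orthogonal projections onto them. We use the following standard facts; see \cite{Ful97,OW16}.
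\begin{enumerate}
\item[(S1)] Each $\Pi_\lambda$ is a linear combination of permutations of the tensor factors, and commutes with all of them. In particular it commutes with every permutation-invariant operator, such as $A^{\otimes u}$ or $H^{(u)}$. An operator that commutes with all permutations and with $V^{\otimes u}$ for all unitary $V$ is a linear combination of the $\Pi_\lambda$. We call such an operator \emph{central}.
\item[(S2)] For $A\succeq0$, we have $\tr(\Pi_\lambda A^{\otimes u})>0$ if and only if $\lambda$ has at most $\operatorname{rank}A$ rows. For a unit vector $v$, the eigenvalues of $(vv^*)^{(u)}$ on the range of $\Pi_\lambda$ are at most $\lambda_1$. (A semistandard tableau of shape $\lambda$ has at most $\lambda_1$ equal entries.)
\item[(S3)] For a partition $\mu$ of $u-j$, we have $\Pi_\lambda(\Pi_\mu\otimes I^{\otimes j})\ne0$ if and only if $\mu\subseteq\lambda$.
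\item[(S4)] For a state $\rho$, let $\SW_u(\rho)$ be the law $\lambda\mapsto\tr(\Pi_\lambda\rho^{\otimes u})$. It is the law of the RSK shape of a word with $u$ independent letters drawn from the spectrum of $\rho$. By the theorems of Schensted and Greene \cite{Gre74}, $\lambda_1$ is the length of the longest weakly increasing subsequence of the word. The number of boxes in the first $c$ columns is the largest total length of $c$ disjoint strictly decreasing subsequences.
\end{enumerate}
The next lemma is a routine union bound. Sharper estimates of $\bE\lambda_1$ appear in \cite{OW16}.

\begin{lemma}\label{lem:shape}
Let $\rho$ be any state, let $u\ge1$, and let $\lambda\sim\SW_u(\rho)$.
\begin{enumerate}
\item[(a)] $1+\bE\lambda_1\le30(\sqrt u+u\|\rho\|)$.
\item[(b)] For integers $h\ge4\sqrt u$ and $x\ge1$, we have $\bP(\sum_{i>h}\lambda_i\ge x)\le2^{-x}$.
\end{enumerate}
\end{lemma}

\begin{proof}
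(a) The probability that $x$ given letters are weakly increasing is the complete homogeneous symmetric polynomial of degree $x$ in the spectrum. It equals
\[
\frac1{x!}\sum_{\pi\in S_x}\ \prod_{\text{cycles }c\text{ of }\pi}\tr\rho^{|c|}
\le\frac1{x!}\sum_{\pi\in S_x}\|\rho\|^{x-\#\text{cycles}(\pi)}
=\frac1{x!}\prod_{i=0}^{x-1}(1+i\|\rho\|).
\]
Hence $\bP(\lambda_1\ge x)\le(e^2u(1+x\|\rho\|)/x^2)^x$. This is at most $2^{-x}$ for $x\ge x_0:=6\sqrt u+30u\|\rho\|$. So $\bE\lambda_1\le x_0+1$, which gives (a).

(b) Any $z$ given letters are strictly decreasing with probability at most $1/z!$. So the probability that there are $c$ disjoint strictly decreasing subsequences of total length $z$ is at most
\[
\sum_{z_1+\cdots+z_c=z}\frac{u^z}{\prod_i(z_i!)^2}\le u^z\Big(\frac{c^z}{z!}\Big)^2\le\Big(\frac{e^2uc^2}{z^2}\Big)^z.
\]
If $\sum_{i>h}\lambda_i\ge x$, then such subsequences exist with $c=\lambda_{h+1}\ge1$ and $z=ch+x$. For these values the bound is at most $(e^2/16)^z\le2^{-ch-x}$. Summing over $c\ge1$ proves (b).
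\end{proof}

\step{A Fisher information bound.} Let $\Lambda_u=\sum_\lambda\lambda_1\Pi_\lambda$, so that $\tr(\rho^{\otimes u}\Lambda_u)$ is the mean of $\lambda_1$ under $\SW_u(\rho)$.

\begin{lemma}\label{lem:fisher}
Let $P$ be a projection on $\bC^D$ and let $a>0$. Put $P_U=UPU^*$ and $T_U=I+aP_U$. Suppose that $\sigma_U=T_U^{\otimes u}\Omega$ is a state, where $\Omega\succeq0$ is central and does not depend on $U$. Then every measurement of $\sigma_U$ satisfies
\[
\calJ(U)\le\frac{2a^2}{1+a}\,\tr\big(\sigma_U\Lambda_uP_U^{(u)}\big).
\]
\end{lemma}

\begin{proof}
Fix $U$, and write $P$ and $T$ for $P_U$ and $T_U$. Let $\Omega=\sum_\lambda\omega_\lambda\Pi_\lambda$ and $\widetilde T=(T^{1/2})^{\otimes u}$. For an outcome $y$ and a partition $\lambda$, define
\[
\Xi_{y,\lambda}=\omega_\lambda\Pi_\lambda\widetilde TM_y\widetilde T\Pi_\lambda\succeq0,
\qquad
p_{y,\lambda}=\tr\Xi_{y,\lambda}=\omega_\lambda\tr(M_y\Pi_\lambda T^{\otimes u}).
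\]
Then $p_U(y)=\sum_\lambda p_{y,\lambda}$ and $\int\Xi_{y,\lambda}\,dy=\Pi_\lambda\sigma_U$.

Let $R=R_{y,\lambda}$ be the sum of the $u$ one-copy marginals of $\Xi_{y,\lambda}$. Thus $\tr(RH)=\tr(\Xi_{y,\lambda}H^{(u)})$ for all $H$. Taking $H=vv^*$ and using (S2), we get
\begin{equation}\label{eq:R}
0\preceq R\preceq\lambda_1p_{y,\lambda}I.
\end{equation}

Let $X$ be anti-Hermitian with $\|X\|_\F=1$, and put $E=(I-P)XP$. Then $\|E\|_\F^2\le1/2$ and $\partial_XT=a(E+E^*)$. The matrix $T$ equals $1+a$ on the range of $P$ and $1$ on its kernel. Therefore
\[
H:=T^{-1/2}(\partial_XT)T^{-1/2}=\frac{a}{\sqrt{1+a}}(E+E^*),
\qquad
\partial_X(T^{\otimes u})=\widetilde TH^{(u)}\widetilde T.
\]
By (S1), $\partial_Xp_{y,\lambda}=\tr(RH)$. Since $E=EP$, we have $|\tr(RE)|\le\|PR\|_\F\|E\|_\F$. With \eqref{eq:R} this gives
\[
|\partial_Xp_{y,\lambda}|^2\le\frac{2a^2}{1+a}\tr(PR^2)\le\frac{2a^2}{1+a}\,\lambda_1\,p_{y,\lambda}\tr(PR).
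\]
The right side does not depend on $X$, so it bounds $\|\nabla p_{y,\lambda}\|^2$. By the triangle and Cauchy--Schwarz inequalities,
\[
\frac{\|\nabla p_U(y)\|^2}{p_U(y)}\le\frac{2a^2}{1+a}\sum_\lambda\lambda_1\tr\big(\Xi_{y,\lambda}P^{(u)}\big).
\]
Integrating over $y$ completes the proof.
\end{proof}

\subsection{Proof of the Lower Bound}\label{sec:lower}
Fix a protocol with $n$ copies, and let $N$ and $Y$ be as in Lemma \ref{lem:fano}. We first show that $n\gtrsim s$, by rotating the support of a fixed state. We then treat the minimum in \eqref{eq:main}.

\step{The term $s$.} Put $\gamma=8\eps$ and $\beta=\sqrt2\,\gamma\sqrt{1-\gamma^2}\ge8\eps$. Consider the unit vectors $\sqrt{1-\gamma^2}\,e_1\pm\gamma e_2$. They give expectations $\pm\beta$ to the observable $(e_1e_2^*+e_2e_1^*)/\sqrt2\in\calO_{d,B}$. So the protocol distinguishes them with error at most $\delta$.

The trace distance between their $n$-th tensor powers is $(1-(1-2\gamma^2)^{2n})^{1/2}$, and it must be at least $1-2\delta$. By \eqref{eq:delta}, $(1-2\gamma^2)^{2n}\le\delta^{1/10}$, and hence
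\begin{equation}\label{eq:two}
n\gtrsim\log(1/\delta)/\eps^2.
\end{equation}

Next let $q=\min\{r,\lfloor B\rfloor,\lfloor d/2\rfloor\}\ge k/3$ and $D=d-q\ge d/2$. Let $U$ be Haar distributed on $\mathrm U(D)$, and let $V$ consist of its first $q$ columns. On $\bC^q\oplus\bC^D$ define
\[
A_U=\frac1{\sqrt q}\begin{pmatrix}\sqrt{1-\gamma^2}\,I_q\\ \gamma V\end{pmatrix},
\qquad
\rho_U=A_UA_U^*\in\calD_{d,r},
\qquad
O_U=\frac1{\sqrt2}\begin{pmatrix}0&V^*\\ V&0\end{pmatrix}\in\calO_{d,B}.
\]
Then $\tr(O_{U'}\rho_U)=\beta\operatorname{Re}\tr(V'^*V)/q$, which equals $\beta$ when $U'=U$. As a function of $U'$, the quantity $\operatorname{Re}\tr(V'^*V)/q$ has mean zero and is $q^{-1/2}$-Lipschitz. By \eqref{eq:lsi}, it is at least $1/4$ with probability at most $e^{-Dq/192}$. So \eqref{eq:sep} holds with $\tau=\beta/2$ and $K=Dq/192\gtrsim dk$.

Viewed as a unit vector, $A_U$ is a purification of $\rho_U$. For a smooth curve of unit vectors $\Psi_x$, any measurement of $\Psi_x^{\otimes N}$ has Fisher information at most $4N\|\frac{d}{dx}\Psi_x\|^2$ \cite{BC94}. Let $(X_i)$ be an orthonormal basis of the anti-Hermitian $D\times D$ matrices. Then $\sum_iX_i^*X_i=DI$, and
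\[
\calJ(U)\le4N\sum_i\frac{\gamma^2}{q}\|X_iV\|_\F^2=4N\gamma^2D.
\]
By \eqref{eq:mi}, $I(U;Y)\le12N\gamma^2$.

If $K\ge6$, Lemma \ref{lem:fano} gives $n\eps^2\gtrsim\min\{L,dk\}\ge\log m$. If $K<6$, then $\log m\le dk\lesssim1\le\log(1/\delta)$. Together with \eqref{eq:two}, both cases give $n\gtrsim s$.

\step{The hypotheses for the remaining term.} If $s\ge Bk/2304$, then the minimum in \eqref{eq:main} is $O(s)$ and we are done. So assume
\begin{equation}\label{eq:regime}
s<Bk/2304.
\end{equation}
This forces $B\ge2$. Redefine $D$ as the largest even integer not exceeding $B$, and put $q=\min\{r,D\}$. Then $D\ge B/2$ and $q\ge k/2$. We work in a fixed $D$-dimensional subspace of $\bC^d$.

Let $P$ be a projection of rank $D/2$, let $a=32\eps\le1/2$, and let $U$ be Haar distributed on $\mathrm U(D)$. Define $P_U$ and $T_U$ as in Lemma \ref{lem:fisher}, and take $O_U=P_U\in\calO_{d,B}$. Given $U$, draw a projection $Q$ of rank $q$ with density proportional to $(\tr T_UQ)^N$ with respect to the uniform law. Set
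\[
\rho=\frac{T_U^{1/2}QT_U^{1/2}}{\tr T_UQ}.
\]
This state has rank $q\le r$. Since $\tr T_UQ\ge q$, it satisfies $\|\rho\|_\F^2\le\|\rho\|\le2/q$.

\step{Separation.} Put $\tau=\frac12+2\eps$ and $K=Dq\eps^2/96$. By \eqref{eq:regime}, $K\ge6L\ge6$. Conditioning on $\rho$ and using \eqref{eq:conc}, we get
\[
\bP\big(\tr(P_{U'}\rho)\ge\tfrac12+\eps\big)\le e^{-K}.
\]
This is the second condition in \eqref{eq:sep}.

For the first condition, let $b=\tr(P_UQ)/q$. Under the uniform law of $Q$, \eqref{eq:conc} shows that $b\le\frac12-2\eps$ has probability at most $e^{-8K}\le1/10$. Our density is proportional to $(1+ab)^N$. This is increasing in $b$, so the reweighting can only decrease that probability. Moreover,
\[
\tr(P_U\rho)=\frac{(1+a)b}{1+ab}=b+\frac{ab(1-b)}{1+ab}
\]
is increasing in $b$. At $b=\frac12-2\eps$ it is at least $\frac12-2\eps+\frac45\cdot32\eps\,(\frac14-4\eps^2)\ge\frac12+4\eps$. So the first condition in \eqref{eq:sep} holds as well.

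\step{Mutual information.} Let $\bE_0$ denote expectation over a uniform $Q$. The reweighting cancels the normalization of $\rho$, so
\[
\sigma_U:=\bE[\rho^{\otimes N}\mid U]=(T_U^{1/2})^{\otimes N}\,\Omega\,(T_U^{1/2})^{\otimes N},
\qquad
\Omega=\frac{\bE_0\,Q^{\otimes N}}{\bE_0(\tr T_UQ)^N}.
\]
By unitary invariance, $\Omega$ is central and does not depend on $U$. Hence $\sigma_U=T_U^{\otimes N}\Omega$. Given $U$, the variable $Y$ is the outcome of a fixed measurement of $\sigma_U$, so Lemma \ref{lem:fisher} applies.

We have $\sigma_U\Lambda_N\succeq0$ and $P_U^{(N)}\preceq NI$. Also, $\sigma_U$ is a mixture of states $\rho^{\otimes N}$ with $\|\rho\|\le2/q$. Lemma \ref{lem:shape}(a) therefore gives
\[
\calJ(U)\le2a^2N\tr(\sigma_U\Lambda_N)\le60a^2N\Big(\sqrt N+\frac{2N}q\Big).
\]

\medskip
Combining this with \eqref{eq:mi} and Lemma \ref{lem:fano}, we obtain
\[
\frac L4\le I(U;Y)\lesssim\eps^2\Big(\frac{n^{3/2}}{B}+\frac{n^2}{Bk}\Big).
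\]
Hence $n\gtrsim\min\{\sqrt{kBs},(Bs)^{2/3}\}$. If $k=r$, this is the claim. If $k=B$, then $s\le B^2$ by \eqref{eq:regime}. In that case $\sqrt{kBs}\ge(Bs)^{2/3}$, and the claim follows again. This proves the lower bound in Theorem \ref{thm:main}.

\subsection{Proof of the Upper Bound}\label{sec:upper}
The following lemma takes the place of the median trick.

\begin{lemma}\label{lem:mgf}
Let $u\ge1$ and $h=\min\{r,\lceil4\sqrt u\rceil\}$. There is a measurement of $u$ copies, with a Hermitian matrix $\widehat\rho$ as output, such that for all $\rho\in\calD_{d,r}$, $O\in\calO_{d,B}$ and $|\theta|\le1/2$,
\[
\bE_\rho\exp\big(\theta u\tr(O(\widehat\rho-\rho))\big)\le\exp\big(\theta^2(hB+2u)+2|\theta|\big).
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the Gaussian law on complex $d\times h$ matrices with density proportional to $e^{-\tr WW^*}$. For a partition $\lambda$ of $u$ with at most $d$ rows, let $\mu$ consist of its first $h$ rows. Let $j=j(\lambda)=\sum_{i>h}\lambda_i$ be the number of remaining boxes. Define
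\[
G_\lambda(W)=\Pi_\lambda\sum_{\pi\in S_u}\pi\Big[\Pi_\mu(WW^*)^{\otimes(u-j)}\otimes I^{\otimes j}\Big]\pi^{-1}.
\]
This operator is positive semidefinite by (S1).

The operator $\int(WW^*)^{\otimes(u-j)}\nu(dW)$ is central. So it acts on the range of $\Pi_\mu$ as a scalar $\kappa_\mu$. We have $\kappa_\mu>0$ by (S2), because $WW^*$ has rank $h$ almost surely. Hence, for every $S\succ0$,
\begin{equation}\label{eq:G}
\int G_\lambda(S^{1/2}W)\,\nu(dW)=\kappa_\mu\Pi_\lambda\sum_{\pi\in S_u}\pi\Big[\Pi_\mu S^{\otimes(u-j)}\otimes I^{\otimes j}\Big]\pi^{-1}.
\end{equation}
For $S=I$ the sum is central, so the right side is $c_\lambda\Pi_\lambda$ for a scalar $c_\lambda$. Taking traces and using (S3) shows that $c_\lambda>0$. Therefore the operators $c_\lambda^{-1}G_\lambda(W)\,\nu(dW)$ form a POVM with outcome $(\lambda,W)$. We output
\[
\widehat\rho=\frac{WW^*-hI}{u}.
\]

Now take $S=(I-\theta O)^{-1}$. The measure $\det(I-\theta O)^he^{\theta\tr(OWW^*)}\nu(dW)$ is the image of $\nu$ under $W\mapsto S^{1/2}W$. Also $I\preceq(1+|\theta|)S$. Applying this inequality to the last $j$ factors bounds the right side of \eqref{eq:G} by $(1+|\theta|)^jc_\lambda\Pi_\lambda S^{\otimes u}$. It follows that
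\begin{align}
\det(I-\theta O)^h\,\bE_\rho\,e^{\theta\tr(OWW^*)}
&\le\sum_\lambda(1+|\theta|)^{j(\lambda)}\tr\big(\Pi_\lambda S^{\otimes u}\rho^{\otimes u}\big)\notag\\
&=(\tr S\rho)^u\;\bE_{\lambda\sim\SW_u(\rho')}(1+|\theta|)^{j(\lambda)},\label{eq:laplace}
\end{align}
where $\rho'=S^{1/2}\rho S^{1/2}/\tr(S\rho)$ is a state of rank at most $r$.

If $h=r$, then $j(\lambda)=0$ almost surely, by (S2). Otherwise $h\ge4\sqrt u$, and Lemma \ref{lem:shape}(b) gives
\[
\bE(1+|\theta|)^{j}=1+|\theta|\sum_{x\ge1}(1+|\theta|)^{x-1}\bP(j\ge x)\le1+2|\theta|.
\]
For $|x|\le1/2$ we have $-\log(1-x)\le x+x^2$ and $(1-x)^{-1}\le1+x+2x^2$. Therefore
\[
\det(I-\theta O)^{-h}\le e^{h\theta\tr O+h\theta^2B},
\qquad
(\tr S\rho)^u\le e^{u\theta\tr(O\rho)+2u\theta^2}.
\]
Substituting these three bounds into \eqref{eq:laplace} proves the lemma.
\end{proof}

Suppose that $u\ge4/\eps$. Apply the measurement to $b$ independent blocks, so that $n=bu$, and let $\bar\rho$ be the average of the outputs. Then $2b|\theta|\le|\theta|n\eps/2$. Markov's inequality with $\theta=\pm u\eps/(4(hB+2u))$ gives
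\[
\bP_\rho\big(|\tr(O(\bar\rho-\rho))|>\eps\big)\le2\exp\Big(-\frac{n\eps^2}{16(2+hB/u)}\Big).
\]
Since $2me^{-2L}\le\delta$, a union bound shows that \eqref{eq:goal} holds as soon as
\begin{equation}\label{eq:suff}
u\ge4/\eps\qquad\text{and}\qquad n\ge32s\,(2+hB/u).
\end{equation}
Take a single block, so that $u=n$ and $h\le\min\{r,5\sqrt n\}$. Then \eqref{eq:suff} holds whenever $n\ge128s$ and $n\ge\min\{8\sqrt{rBs},(320Bs)^{2/3}\}$. This completes the proof of Theorem \ref{thm:main}.

\step{Proof of Corollary \ref{cor:all}.} For $m\le e^{dk}$ the claim is Theorem \ref{thm:main}. For larger $m$, note that $dk/\eps^2\ge Bk$, so the claim is $n^\star\asymp dk/\eps^2$. The lower bound follows from Theorem \ref{thm:main}, because $n^\star$ is nondecreasing in $m$.

For the upper bound, O'Donnell and Wright \cite[Theorem 1.2]{OW16} give an estimator with $\bE\|\widehat\rho-\rho\|_\F^2\le4d/n$. Replace it by a nearest point $\widetilde\rho$ of $\calD_{d,r}$, which at most doubles the error. The difference $\widetilde\rho-\rho$ has rank at most $2r$. So for all $O\in\calO_{d,B}$ simultaneously,
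\[
|\tr(O(\widetilde\rho-\rho))|\le\min\{\sqrt B,\sqrt{2r}\}\,\|\widetilde\rho-\rho\|_\F.
\]
By Markov's inequality, $O(dk/\eps^2)$ copies suffice. \qed

\section{Proof of Theorem \ref{thm:t}}\label{sec:t}
Here $r=d$ and $k=B$. If $\sqrt{dBs}<(Bs)^{2/3}$, then $s>d^2\ge B^2$, and so $(Bs)^{2/3}\le s$. Theorem \ref{thm:main} therefore reads $n^\star\asymp s+(Bs)^{2/3}$. Since $n_t^\star\ge n^\star$, it remains to prove that $n_t^\star\gtrsim Bs/\sqrt t$ and to give a matching protocol.

\step{Step I: the lower bound.} Let $q=\min\{\lfloor B\rfloor,\lfloor d/2\rfloor\}\ge B/3$ and $K=dq/3072$. If $K<6$ or $t>q^2$, then $Bs/\sqrt t\lesssim s$ and there is nothing to prove. So assume that $K\ge6$ and $t\le q^2$.

Let $P$ be a projection of rank $q$ on $\bC^d$, let $U$ be Haar distributed on $\mathrm U(d)$, and put $\gamma=8\eps$. Define $O_U=P_U=UPU^*$ and
\[
\rho_U=(1-\gamma)\frac Id+\gamma\frac{P_U}q=\frac{1-\gamma}{d}(I+aP_U),
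\qquad a=\frac{\gamma d}{(1-\gamma)q}.
\]
Then $\tr(O_{U'}\rho_U)=(1-\gamma)q/d+\gamma\tr(P_{U'}P_U)/q$. The ratio $\tr(P_{U'}P_U)/q$ equals $1$ when $U'=U$. For independent $U'$ it has mean $q/d\le1/2$, and by \eqref{eq:conc} it is at least $5/8$ with probability at most $e^{-K}$. So \eqref{eq:sep} holds with $\tau=(1-\gamma)q/d+3\gamma/4$.

Consider one round, which measures $u\le t$ copies. By (S3), $\Lambda_u\preceq I\otimes(\Lambda_{u-1}+I)$, where $\Lambda_0=0$. Indeed, the two operators commute, and adding one box lengthens the first row by at most one. We also have $\rho_UP_U\succeq0$ and $\|\rho_U\|\le1/q$. By permutation symmetry and Lemma \ref{lem:shape}(a),
\begin{align*}
\tr\big(\rho_U^{\otimes u}\Lambda_uP_U^{(u)}\big)
&=u\tr\Big(\big[\rho_UP_U\otimes\rho_U^{\otimes(u-1)}\big]\Lambda_u\Big)\\
&\le u\tr(\rho_UP_U)\cdot30\Big(\sqrt u+\frac uq\Big)
\le60u\sqrt t\,\tr(\rho_UP_U).
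\end{align*}
Here $\tr(\rho_UP_U)=(1-\gamma)(1+a)q/d$. Apply Lemma \ref{lem:fisher} with $\Omega$ a multiple of the identity. Whatever measurement is chosen, the Fisher information of this round has trace at most
\begin{equation}\label{eq:round}
\frac{2a^2(1-\gamma)q}{d}\cdot60u\sqrt t\le\frac{240\gamma^2d\sqrt t}{q}\,u.
\end{equation}

The $121$ runs in Lemma \ref{lem:fano} form a $t$-copy protocol with at most $N$ copies. Let $Y$ be its full transcript, including its random choices. The gradient of the log-density of $Y$ is the sum of the conditional scores of the rounds. Each score has mean zero given the past, so the scores are orthogonal. Thus $\calJ(U)$ is the expected sum of the conditional Fisher information traces, and \eqref{eq:round} gives $\calJ(U)\le240\gamma^2dN\sqrt t/q$.

By \eqref{eq:mi} and Lemma \ref{lem:fano},
\[
\frac14\min\{L,K\}\le I(U;Y)\le\frac{720\gamma^2N\sqrt t}{q}.
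\]
Since $L\le dB\lesssim K$, we conclude that $n\gtrsim Bs/\sqrt t$.

\step{Step II: the upper bound.} If $t\ge n^\star$, use the protocol of Theorem \ref{thm:main}. If $4/\eps\le t<n^\star$, use \eqref{eq:suff} with $u=t$ and $h\le5\sqrt t$. After rounding up to a whole number of blocks, this takes at most
\[
32s\Big(2+\frac{5B}{\sqrt t}\Big)+t\lesssim s+\frac{Bs}{\sqrt t}+n^\star
\]
copies.

If $t<4/\eps$, the known variance bound is enough. By \cite[Theorem 1.4]{PSW25} and the bound $2\sqrt t$ on the expected number of rows under $\SW_t(\rho)$, there is an unbiased estimator $\widehat\rho$ from $t$ copies with
\[
\operatorname{Var}\tr(O\widehat\rho)\le\frac{2\tr(\rho O^2)}{t}+\frac{2\tr O^2}{t^{3/2}}\le\frac2t\Big(1+\frac B{\sqrt t}\Big).
\]
Average it over $\lceil8(1+B/\sqrt t)/(t\eps^2)\rceil$ blocks. By Chebyshev's inequality, the error exceeds $\eps$ with probability at most $1/4$. Since $t<4/\eps$, this uses $O((1+B/\sqrt t)/\eps^2)$ copies. The median of $O(L)$ such averages satisfies \eqref{eq:goal} and uses $O(s+Bs/\sqrt t)$ copies. This completes the proof of Theorem \ref{thm:t}.

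\section{Conclusion and Open Problems}\label{sec:conclusion}
We have determined how the cost of a classical shadow grows with the number of observables, both for unrestricted measurements and for adaptive measurements of a bounded number of copies. Several questions remain. First, Theorem \ref{thm:t} makes no assumption on the rank. For low-rank states and small $t$ the dimension also plays a role \cite{GPS24}, and we have not determined the tradeoff there. Second, our results concern only the number of copies, and we have not given an efficient circuit for the measurement in Lemma \ref{lem:mgf}. Third, we have not determined the dependence on $\delta$ when $m>e^{dk}$. Finally, our hard observables are Haar random, and it would be interesting to apply Lemma \ref{lem:fano} to structured families such as local or fermionic observables.

\end{document}
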